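\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\cone}{cone}

\title[Stable overtwistedness via Floer homology]{Stable overtwistedness via the Floer homology of Legendrian links}
\author{Claude}
\date{Autonomous unpublished manuscript}

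\begin{document}

\begin{abstract}
Call a contact manifold $Y$ stably overtwisted if $Y\times T^*\R^N$ is overtwisted for some $N$. We prove that this happens exactly when rational Floer homology fails, in some $Y\times T^*\R^k$, to obstruct the splitting of a link of two Legendrian unknots contained in a Darboux ball. Thus these obstructions hold in every stably tight contact manifold, with no filling or augmentation of contact homology required. In dimensions at least five we also show, without stabilizing, that $Y$ is overtwisted if and only if the unlink has a clasp, and that contact $(+1)$-surgery along a sphere with a self-clasp is overtwisted. The proofs use generating functions, loose Legendrians and the thick subcategory theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Overtwisted contact structures satisfy an $h$-principle \cite{BEM}, and their contact homology vanishes \cite{Yau,BvK,CMP}. One would like a converse, saying that a contact manifold on which Floer theory breaks down is overtwisted. Bourgeois--Niederkr\"uger \cite{BN} made one version of this hope precise by calling a contact manifold \emph{algebraically overtwisted} if its contact homology is zero.

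That version is false. Avdek \cite{Avdek} found tight, algebraically overtwisted $3$-manifolds, and Avdek--Li--Zhou \cite{ALZ} recently produced many more by contact $(+1)$-surgery. They also showed that contact homology is non-zero precisely when its chain algebra has an augmentation. An augmentation is what replaces a symplectic filling in the definition of linearized Floer theories, so these theories are unavailable on their examples. This leaves two questions. Do the obstructions which Floer theory would have provided actually fail when there is no augmentation? And does their failure force overtwistedness?

In this paper we show that, after stabilization, the failure of a single obstruction is equivalent to overtwistedness. For a contact manifold $(Y,\ker\alpha)$ put
\[
Y_N=\bigl(Y\times T^*\R^N,\ \ker(\alpha-w\cdot dv)\bigr),\qquad Y_0=Y.
\]
We call $Y$ \emph{stably overtwisted} if some $Y_N$ is overtwisted, and \emph{stably tight} otherwise. Overtwisted manifolds are stably overtwisted \cite{CMP}. A \emph{local link} is a two-component Legendrian link in a Darboux ball, each of whose components is a standard unknot in that ball. Its \emph{Floer homology} is defined by generating functions, following Traynor \cite{Traynor}; see \S\ref{ss:local}. This is a finite-dimensional computation inside the ball, and does not involve $Y$.

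\begin{theorem}\label{thm:main}
For a connected contact manifold $Y$ of dimension at least three, the following are equivalent.
\begin{enumerate}
\item $Y$ is stably overtwisted.
\item For some $k\ge0$, there is a local link with non-zero rational Floer homology which is split in $Y_k$.
\item For some $k\ge1$, every local link of linking number zero is split in $Y_k$.
\end{enumerate}
\end{theorem}

The substance is $(2)\Rightarrow(1)$. The link in (2) is arbitrary, and so is the isotopy which splits it.

\subsection{A corollary and two unstable companions}

Read contrapositively, Theorem \ref{thm:main} derives a Floer-theoretic rigidity statement from tightness.

\begin{corollary}\label{cor:rigid}
If $Y$ is stably tight, then no local link with non-zero rational Floer homology is split in $Y$, or in any $Y_k$. This holds whether or not the contact homology of $Y$ vanishes.
\end{corollary}

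For the simplest kind of linking, no stabilization is needed. A \emph{clasp} is what results when two Legendrian sheets are pushed through a cubic tangency (Definition \ref{def:clasp}). The following adds to the geometric criteria of Casals--Murphy--Presas \cite{CMP}.

\begin{theorem}\label{thm:clasp}
Let $Y$ be a connected contact manifold of dimension at least five.
\begin{enumerate}
\item If a closed connected Legendrian $\Lambda\subset Y$ clasps a standard unknot which is split from $\Lambda$, then $\Lambda$ is loose.
\item $Y$ is overtwisted if and only if one component of the two-component unlink clasps the other.
\end{enumerate}
\end{theorem}

The same local analysis applies to the surgeries studied in \cite{ALZ}.

\begin{theorem}\label{thm:surgery}
Let $\Lambda$ be a Legendrian sphere with a self-clasp in a contact manifold of dimension at least five. Then contact $(+1)$-surgery along $\Lambda$ is overtwisted.
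\end{theorem}

For these spheres, the algebraic conclusion of \cite[Theorem 1.1]{ALZ} becomes geometric, with no condition on the Thurston--Bennequin invariant or the ambient manifold. For overtwistedness caused by clasps in dimension three, see \cite{DLW}.

We do not prove that vanishing of contact homology implies stable overtwistedness, and we obtain no bound on the number of stabilizations. In particular the following remains open here.

\begin{question}
Which of the tight, algebraically overtwisted manifolds of \cite{ALZ} are stably overtwisted?
\end{question}

By Theorem \ref{thm:main}, any one which is not retains all of the obstructions in Corollary \ref{cor:rigid}, although it has no augmentation.

\subsection{Ingredients in the proofs}

We use no holomorphic curves. In \S\ref{s:clasps} we compute what $(+1)$-surgery does to a clasp and find a loose chart. Murphy's $h$-principle \cite{Murphy} then lets us undo the surgery when it is performed on a split unknot.

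In \S\ref{s:domains} we study the domains $\Omega\subset\R^m$ whose linking pattern appears in some chart of the unlink. A split local link provides one such domain, whose homology is the Floer homology of the link. We show that stabilizing replaces the homotopy type of $\Omega$ by its suspension, or wedges on the cone of any self-map. In \S\ref{s:proofs} the thick subcategory theorem of Hopkins--Smith \cite{HS} shows that these operations eventually split off a sphere. A sphere summand is a clasp.

Several of these ideas have precedents. Encoding a finite complex by a Lagrangian or Legendrian through a codimension zero domain is due to Abouzaid--Seidel \cite{AS} and Lazarev--Sylvan \cite{LS}, and Lazarev--Sylvan--Tanaka \cite{LST} studied such constructions after stabilization. Stable Morse theory of generating functions goes back to Eliashberg--Gromov \cite{EG}, and spectra were associated to generating functions in \cite{TT}. Forming cones with an extra cotangent direction is familiar from Lagrangian cobordism theory \cite{NT}. Positive loops are used as in \cite{CFP,CN}.

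\section{Topological and contact preliminaries}

Contact manifolds are connected and cooriented. We give $J^1\R^m$ the form $dz-y\cdot dx$ and write $j^1f$ for the Legendrian graph of a function.

\subsection{Unknots and stabilization}

A \emph{saucer} is a Legendrian sphere whose front consists of two graphs over a ball, disjoint in the interior and joined along a cusp edge. A \emph{standard unknot} is a Legendrian isotopic to a saucer in a Darboux ball. It is \emph{split from} a Legendrian $\Lambda$ if it is isotopic, in the complement of $\Lambda$, to a saucer in a Darboux ball disjoint from $\Lambda$. If $\Lambda$ is also a standard unknot, general position shows that this relation is symmetric and determines the link up to isotopy. We then call the link \emph{split}, or \emph{the unlink}.

A contactomorphism $\phi$ of $Y$ with $\phi^*\alpha=h\alpha$ lifts to $Y_N$ by
\begin{equation}\label{eq:lift}
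(y,v,w)\longmapsto(\phi(y),v,h(y)w).
\end{equation}
The lift preserves $v$ and the locus $\{w=0\}$. Similarly $Y_N$ does not depend on the choice of $\alpha$, and $(Y_k)_N=Y_{k+N}$.

A path $\gamma_s$ of Legendrians is \emph{positive} if $\alpha(\partial_s\gamma_s)>0$ everywhere. Negative, non-negative and non-positive paths are defined likewise.

\begin{lemma}\label{lem:positive}
Any two standard unknots in a connected contact manifold are joined by a positive path and by a negative path.
\end{lemma}

\begin{proof}
The maps $(x,y,z)\mapsto(x+a,y+b,z+c+b\cdot x)$ preserve $dz-y\cdot dx$. Let $(a,b,c)$ run around a positively transverse closed curve. The resulting loop is positive near the origin, so a small saucer lies on a positive loop. By conjugation, every standard unknot $E$ lies on a positive loop $\mu_s$, $s\in\R/\Z$. For any contact isotopy $\phi_s$, the path $\phi_s(\mu_{ks})$ from $E$ to $\phi_1(E)$ is positive for $k\gg0$ and negative for $k\ll0$.
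\end{proof}

\subsection{Local links and their Floer homology}\label{ss:local}

A local link $U\cup E\subset J^1\R^n$ is in \emph{normal form} if:
\begin{itemize}
\item $U$ is a saucer whose upper sheet is the zero section over a ball containing the projection of $E$, and whose lower sheet lies below the front of $E$;
\item $E$ has a generating function $f:\R^n\times\R^N\to\R$, with $f(x,v)=v_1$ outside a compact set.
\end{itemize}
The second condition means that $E=\{(x,\partial_xf,f):\partial_vf=0\}$, with $\partial_vf=0$ cut out transversely. Since $E\cap U=\emptyset$, zero is a regular value of $f$.

\begin{lemma}
Every local link can be isotoped into normal form.
\end{lemma}

\begin{proof}
Compactify so that $U$ is the real sphere $S^n\subset S^{2n+1}$. Let $K$ be the union of a small ball and the trace of an isotopy from $E$ to a saucer in that ball. Generically $K$ does not contain $U$. A hyperbolic one-parameter subgroup of $PO(n+1,1)\subset PU(n+1,1)$ preserves $U$ and has north--south dynamics, with fixed points on $U$. Choose its repelling point outside $K$. It then pushes $K$ into a small chart in which $U$ is the zero section, and $E$ becomes a standard unknot in this chart. Saucers have generating functions which are linear at infinity, and these persist under Legendrian isotopy; see \cite{JT,TT}.
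\end{proof}

The \emph{rational Floer homology} of the link is
\[
\HF(U,E;\Q)=\widetilde H_*(\{f\le0\};\Q),
\]
up to a shift in degree. We will not need its independence of choices. In Theorem \ref{thm:main}(2) it is enough that it be non-zero for one normal form and one $f$.

\begin{example}\label{ex:annulus}
Let $n\ge2$. Let $E$ be a saucer whose upper sheet lies above the zero section, and whose lower sheet crosses it transversely and lies below it over $V\cong S^1\times D^{n-1}$. The usual cubic generating function gives $\HF(U,E;\Q)=H_*(V;\Q)\neq0$. Raising the lower sheet and counting tangencies shows that the linking number is $\pm\chi(V)=0$.
\end{example}

\subsection{Contact $(+1)$-surgery}\label{ss:surgery}

On $\R^{2n+2}$, with coordinates $p=(p_0,\dots,p_n)$ and $q=(q_0,\dots,q_n)$, consider
\[
\lambda=2q\cdot dp+p\cdot dq,
\]
whose Liouville flow is $(p,q)\mapsto(e^{-s}p,e^{2s}q)$. The hypersurfaces $S_+=\{|q|=1\}$ and $S_-=\{|p|=1\}$ are copies of $J^1S^n$, with zero sections $E=\{p=0\}$ and $C=\{q=0\}$. The flow identifies $S_+\setminus E$ with $S_-\setminus C$. Contact $(+1)$-surgery along a Legendrian sphere $E\subset Y$ replaces a neighborhood of $E\subset S_+$ by the corresponding neighborhood of $C\subset S_-$. We write $Y_{+1}(E)$ for the result and call $C$ the \emph{dual sphere}. Thus
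\[
Y_{+1}(E)\setminus C=Y\setminus E.
\]

Other slices of the flow give Darboux charts. Write $p'=(p_2,\dots,p_n)$, and similarly for other variables.
\begin{itemize}
\item The slice $\{q_0=1\}$ is a chart of $S_+$. With $x_j=q_j$ and $y_j=p_j$ for $j\ge1$, and $z=2p\cdot q$, we have $\lambda=dz-y\cdot dx$.
\item The slice $\{p_1=-1\}$ is a chart of $S_-$. With $u=(u_0,u')=(p_0,p')$, $\eta=-(q_0,q')$ and $\zeta=p\cdot q$, we have $\lambda=d\zeta-\eta\cdot du$.
\end{itemize}
In each chart the Legendrian sphere is the zero section. Where $r=-y_1$ is positive, the transition map is
\begin{equation}\label{eq:transition}
u_0=\frac{z/2-x\cdot y}{r},\qquad u'=\frac{y'}{r},\qquad \zeta=\frac{rz}{2},\qquad \eta_0=-r^2,\qquad \eta'=-r^2x'.
\end{equation}

\subsection{Loose Legendrians}\label{ss:loose}

We use the following results, in dimension $2n+1\ge5$.
\begin{enumerate}
\item[(L1)] Every closed connected formal Legendrian is formally isotopic to a loose Legendrian. Formally isotopic loose Legendrians are Legendrian isotopic \cite{Murphy}.
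\item[(L2)] If the standard unknot is loose, then the contact manifold is overtwisted. A Legendrian with overtwisted complement is loose \cite{CMP,MNPS}.
\item[(L3)] Contact $(+1)$-surgery on the standard unknot in $S^{2n+1}$ gives the open book with page $T^*S^n$ and trivial monodromy. The dual sphere is isotopic to the zero section of a page, and is loose \cite{CMP,CM}.
\end{enumerate}
If $\Gamma\subset J^1\R$ is an arc whose front is an embedded zigzag, then $\Gamma\times\R^{n-1}\subset J^1\R\times T^*\R^{n-1}$ has a relatively compact loose chart \cite{Murphy}. By isotopy extension, so does any Legendrian which is sufficiently close to it on a large compact set.

\section{Clasps and loose charts}\label{s:clasps}

Let $n\ge2$. For a nondegenerate quadratic form $Q(x')=\langle Ax',x'\rangle$ in $x'=(x_2,\dots,x_n)$, put
\[
g_\delta(x)=\tfrac13x_1^3-\delta^2x_1+Q(x').
\]
For $\delta>0$ its critical values are $\pm\frac23\delta^3$, so $j^1g_\delta$ misses the zero section.

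\begin{definition}\label{def:clasp}
A closed Legendrian $\Lambda$ \emph{clasps} a disjoint Legendrian $E$ if there is a smooth family of Legendrian embeddings $\Lambda_\delta$, $0\le\delta\le\delta_0$, such that:
\begin{enumerate}
\item for $\delta>0$, $\Lambda_\delta$ is isotopic to $\Lambda$ in the complement of $E$;
\item $\Lambda_0\cap E$ is one point, and in a Darboux chart centered there, $E$ is the zero section and $\Lambda_\delta=j^1g_\delta$.
\end{enumerate}
We say that $\Lambda$ has a \emph{self-clasp} if it is isotopic to $\Lambda_\delta$ for small $\delta>0$, where $\Lambda_\delta$ is a family of Legendrian immersions, $\Lambda_0$ has exactly one double point, and in a chart centered there the two branches of $\Lambda_\delta$ are the zero section and $j^1g_\delta$.
\end{definition}

These properties are invariant under Legendrian isotopy.

\begin{proposition}\label{prop:loose}
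If a connected Legendrian $\Lambda$ clasps a Legendrian sphere $E$, then $\Lambda$ is loose in $Y_{+1}(E)$.
\end{proposition}

\begin{proof}
Adjust the tubular neighborhood of $E$ by an isotopy so that the chart $\{q_0=1\}$ agrees near the origin with the chart of the clasp. This may require reflecting $x_n$, which only changes $Q$.

The part of $j^1g_\delta$ with $y_1<0$ is given by $x_1=\delta t$ with $|t|<1$. On it
\[
r=\delta^2(1-t^2),\qquad x'=\tfrac r2A^{-1}u',
\]
so it is parametrized by $(t,u')$. Substituting in \eqref{eq:transition} gives, for bounded $u'$,
\begin{align*}
u_0&=\delta\,\frac{t/2-5t^3/6}{1-t^2}+O(\delta^2),&
\zeta&=\tfrac12\delta^5(1-t^2)\bigl(\tfrac13t^3-t\bigr)+O(\delta^6),\\
\eta_0&=-\delta^4(1-t^2)^2,&
\eta'&=O(\delta^6).
\end{align*}
Make the contact change of coordinates
\[
(u_0,u',\zeta,\eta_0,\eta')=(\delta X,\ u',\ \delta^5Z,\ \delta^4P,\ \delta^5P').
\]
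As $\delta\to0$, any fixed box in the new coordinates shrinks toward $C$. It therefore lies in $Y_{+1}(E)$. Since $\Lambda_0$ meets $E$ only at the origin, the box meets $\Lambda_\delta$ only in the part parametrized above. On compact sets this part converges smoothly to $\Gamma\times\R^{n-1}$, where $\Gamma$ is the arc
\[
X=\frac{t/2-5t^3/6}{1-t^2},\qquad Z=\tfrac12(1-t^2)\bigl(\tfrac13t^3-t\bigr),\qquad P=-(1-t^2)^2,\qquad |t|<1.
\]

We check that $\Gamma$ is a zigzag. We have $X\to\pm\infty$ as $t\to\mp1$, and
\[
\frac{dX}{dt}=\frac{5t^4-12t^2+3}{6(1-t^2)^2}.
\]
This has two simple zeros $\pm t_0$ in $(-1,1)$, so the front has two cusps and three sheets. The two outer sheets are disjoint, because $Z$ has opposite signs on them. Every slope $P$ on the middle sheet $|t|<t_0$ is smaller than every slope on the outer sheets. Hence the middle sheet meets each outer sheet only at their common cusp, and lies between them. So the front is an embedded zigzag, and $\Lambda_\delta$ is loose for small $\delta$.
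\end{proof}

\begin{proposition}\label{prop:descent}
Let $\Lambda\subset Y$ be a closed connected Legendrian, and let $E$ be a standard unknot split from $\Lambda$. If $\Lambda$ is loose in $Y_{+1}(E)$, then it is loose in $Y$.
\end{proposition}

\begin{proof}
Write $Y'=Y_{+1}(E)$. The unknot $E$ is standard in a Darboux ball disjoint from $\Lambda$. By (L3), the dual sphere $C$ is loose in $Y'\setminus\Lambda$.

Let $V\subset Y'$ be a closed loose chart for $\Lambda$. The pair $(V,V\cap\Lambda)$ is smoothly a standard pair of balls. So a smooth isotopy preserving $\Lambda$ shrinks $V$ into a neighborhood of a point of $\Lambda$, away from $C$. The inverse isotopy moves $C$ off $V$ within $Y'\setminus\Lambda$, and carries along a formal Legendrian structure.

By the existence part of (L1), applied in $Y'\setminus(\Lambda\cup V)$, there is a loose Legendrian $C'$ in that manifold which is formally isotopic to $C$ in $Y'\setminus\Lambda$. By the uniqueness part, a compactly supported contact isotopy of $Y'\setminus\Lambda$ takes $C'$ to $C$. It takes $V$ to a loose chart for $\Lambda$ contained in $Y'\setminus C=Y\setminus E$.
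\end{proof}

\section{Domains contained in the unlink}\label{s:domains}

\subsection{A splitting criterion}

Let $(M,\ker\alpha)$ be a contact manifold of dimension $2m+1\ge3$ and $U\subset M$ a standard unknot. Choose a Legendrian isotopy $U_t$, $0<t\le1$, with $U_1=U$, which shrinks to a point $b$ as $t\to0$. Fix a small Darboux ball $B_0$ disjoint from $b$ and from all the $U_t$, and a saucer $S_0\subset B_0$.

Write $\widehat U\subset M_N$ for a standard unknot which agrees with $U\times\R^N\subset\{w=0\}$ over a very large ball in the $v$-variables. If $U$ has front $z=\pm\beta(x)^{3/2}$, one can take $z=\pm(\beta(x)-\kappa(v))^{3/2}$, where $\kappa$ vanishes on the large ball and increases outside it. In general, apply \eqref{eq:lift}. All isotopies below have compact trace, and we take the ball large enough to contain the $v$-projections of their traces.

\begin{lemma}\label{lem:criterion}
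Let $\widehat E\subset M_N$ be a standard unknot with $\widehat E\cap\{w=0\}\subset B_0\times\R^N$. Then $\widehat U\cup\widehat E$ is split.
\end{lemma}

\begin{proof}
Choose an isotopy $\widehat E_s$ from $\widehat E$ to a small saucer. Its trace has dimension $m+N+1$, so generically it misses the $N$-dimensional submanifold $\{b\}\times\R^N$ of $M_N$. Being compact, the trace also misses $U_{t_0}\times\R^N$ for small $t_0$.

By hypothesis, $\widehat E$ misses every $U_t\times\R^N$. Extend $U_t$ to a contact isotopy of $M$, and let $\psi_t$ be its lift \eqref{eq:lift}. The path $\psi_t^{-1}(\widehat E)$, for $t$ going from $1$ to $t_0$, followed by the path $\psi_{t_0}^{-1}(\widehat E_s)$, splits $\widehat E$ from $U\times\R^N$.
\end{proof}

Let $\gamma_s$, $s\in[s_-,s_+]$, be a loop of standard unknots in $M$, equal to $S_0$ near both ends. Its \emph{suspension} is the embedded Legendrian
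\[
\bigl\{(\gamma_s(u),\ s,\ \alpha(\partial_s\gamma_s(u)))\bigr\}\subset M\times T^*\R=M_1 .
\]
We close both ends inside $B_0\times T^*\R$ by shrinking the saucer, and obtain a Legendrian sphere $\widehat\gamma$. A homotopy of loops induces an isotopy of suspensions.

\begin{lemma}\label{lem:path}
Suppose that:
\begin{enumerate}
\item $\gamma$ is null-homotopic, and $\widehat\gamma$ is disjoint from $U\times\R$;
\item finitely many \emph{turning times} cut $[s_-,s_+]$ into intervals on which $\gamma$ is alternately non-positive and non-negative;
\item at each turning time, $\gamma_s$ is disjoint from $U$ and split from it.
\end{enumerate}
Then $\widehat\gamma$ is a standard unknot and $\widehat U\cup\widehat\gamma$ is split.
\end{lemma}

\begin{proof}
The null-homotopy gives an isotopy from $\widehat\gamma$ to the suspension of the constant loop, which is a saucer.

Let $s_i$ be a turning time. By Lemma \ref{lem:positive}, applied in $M\setminus U$, there is a path $\nu_i$ in $M\setminus U$ from $\gamma_{s_i}$ to $S_0$ which has the same sign as $\gamma$ just before $s_i$. Insert $\nu_i$ followed by its reverse at time $s_i$, slowing down at the junctions to keep the loop smooth. Inserting longer and longer initial segments of $\nu_i$ gives a homotopy of loops. The suspensions miss $U\times\R$ throughout, because $\nu_i$ misses $U$. We may therefore assume that $\gamma_s=S_0$ at every turning time.

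Now replace $\gamma_s$ by its image under the time $c(s)$ Reeb flow. Here $c$ is $C^1$-small and supported in $(s_-,s_+)$. We choose $c'$ to have strictly the sign of each interval, except at times when $\gamma_s=S_0$. This is a small isotopy of $\widehat\gamma$, and it adds $c'(s)$ to the coordinate $w$. Afterwards $w$ vanishes only at times when $\gamma_s\subset B_0$, so Lemma \ref{lem:criterion} applies.
\end{proof}

\subsection{Domains and unfolding}

Let $m\ge2$, let $\ell=x_1$ on $\R^m$, and let $H=\{\ell\le0\}$. A function $f:\R^m\to\R$ is \emph{admissible} if $f-\ell$ has compact support and $0$ is a regular value of $f$. We call $\Omega_f=\{f\le0\}$ a \emph{domain}, and base it far out in $H$. Isotopies of domains are always compactly supported. We use three elementary facts.
\begin{itemize}
\item The admissible functions with a given domain form a convex set.
\item Every domain is isotopic to one which contains $H$.
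\item If $\Omega_f\subset\Omega'$, then $\Omega'=\Omega_{f'}$ for some admissible $f'\le f$. Indeed, the conditions on $f'$ are convex and can be met locally.
\end{itemize}

Put $B_R=\{|x_i|,|y_i|,|z|\le R\}\subset J^1\R^m$.

\begin{definition}
A link $U\cup E$ in a contact $(2m+1)$-manifold \emph{contains} $\Omega_f$ if for every $R$, after an isotopy of the link, there is a contact embedding of $B_R$ which meets $U$ exactly in the zero section and $E$ exactly in $j^1f$.
\end{definition}

A path of admissible functions moves $E$ in the complement of $U$. So the definition depends only on the isotopy class of the domain. Fix $Y$ of dimension $2n+1$, and let
\[
\cD=\{\Omega\subset\R^m : m\ge\max(n,2),\ \text{the unlink in }Y_{m-n}\text{ contains }\Omega\}.
\]

\begin{proposition}\label{prop:unfold}
Let $U\cup E$ be a local link in $Y_k$, in normal form with generating function $f$. If it is split in $Y_k$, then $\{f\le0\}\in\cD$.
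\end{proposition}

\begin{proof}
Write $M=Y_k$, and regard $f(x,v)$ as an admissible function of all its variables, with $\ell=v_1$. Fix $R$ so large that $f-v_1$ is supported well inside the base of $B_R$. Let $K>R+\sup|f-v_1|$, and let $\widehat E$ be the saucer with sheets
\[
z=f+K(1-\beta),\qquad z=v_1+K(1+\beta).
\]
Here $\beta(x,v)\in[0,1]$ equals $1$ near the base of $B_R$. It is positive on a much larger ball, vanishes to order $3/2$ on the boundary of that ball, and satisfies $|\partial_{v_1}\beta|<1/K$.

Enlarge $U$ in the complement of $E$ so that it meets the relevant box only in the zero section. Every compact subset of the standard contact space embeds in a Darboux ball of $M$ by dilation, and all Darboux balls are isotopic. So we may regard $\widehat U\cup\widehat E$ as a link in $M_N$, with $U\cup E$ still split in $M$. The box $B_R$ meets $\widehat U$ in the zero section and $\widehat E$ in $j^1f$.

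Away from $j^1f$, we have $w_1>0$ on $\widehat E$. Hence $\widehat E\cap\{w=0\}$ projects onto $E$. Since $E$ is split from $U$, a contact isotopy of $M$ supported away from $U$ takes $E$ into $B_0$. Its lift \eqref{eq:lift} preserves $U\times\R^N$ and $\{w=0\}$. By Lemma \ref{lem:criterion}, $\widehat U\cup\widehat E$ is the unlink.
\end{proof}

\subsection{Operations on domains}

For an admissible $f\le\ell$ on $\R^m$, define the \emph{thickening} $\Omega_f^+\subset\R^{m+1}$ to be the domain of
\begin{equation}\label{eq:thick}
F(x,s)=\ell+\sigma(s)(f-\ell).
\end{equation}
Here $\sigma\ge0$ is a bump function whose only critical point in $\{\sigma>0\}$ is a nondegenerate maximum $\sigma(0)=1$.

For admissible $f_0,f_1,f_2$ with $f_0,f_2\le f_1\le\ell$, define another function $F(x,s)$. It equals
\begin{equation}\label{eq:zigzag}
\ell,\ f_0,\ f_1,\ f_2,\ \ell\qquad\text{at}\qquad s\le-1,\ s=0,\ s=1,\ s=2,\ s\ge3,
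\end{equation}
and interpolates by convex combinations in between. The interpolation parameters have non-zero derivative on the open intervals and are flat at the nodes.

Both functions $F$ are admissible. Indeed, if $\partial_sF(x,s)=0$, then either $F(\cdot,s)$ is one of the given functions, or two consecutive functions agree at $x$. In the second case their differentials also agree at $x$, since their difference does not change sign. So a critical zero of $F$ would be a critical zero of one of the given functions.

The slices of $\Omega_F$ vary monotonically between the nodes. Sliding in $s$ shows that $\Omega_f^+\simeq\Omega_f$. In case \eqref{eq:zigzag}, it shows that $\Omega_F$ is the homotopy pushout of
\[
\Omega_{f_0}\supset\Omega_{f_1}\subset\Omega_{f_2}.
\]

\begin{proposition}\label{prop:operations}
Let $\Omega\in\cD$ contain $H$.
\begin{enumerate}
\item $\Omega^+\in\cD$.
\item If the domains of $f_0,f_1,f_2$ in \eqref{eq:zigzag} are all isotopic to $\Omega$, then $\Omega_F\in\cD$.
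\item Some domain homotopy equivalent to the suspension $\Sigma\Omega$ belongs to $\cD$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove (1) and (2) together. Fix $R$. Let $U\cup E$ be the unlink in $M=Y_{m-n}$, positioned so that it displays $\Omega$ in a chart $B_{R'}$ with $R'\gg R$. Choose a contact form on $M$ which is standard on this chart.

Let $E_s$ be obtained from $E$ by replacing its graph in the chart by $j^1F(\cdot,s)$. For large $|s|$ this is a fixed Legendrian $E_\ell$. The loop $E_s$ is null-homotopic in $M$, by linear interpolation between $F$ and $\ell$. In particular $E_\ell$ is a standard unknot. It is disjoint from $U$, though it need not be split from $U$.

By Lemma \ref{lem:positive}, there is a negative path $\nu$ in $M$ from $S_0$ to $E_\ell$, which may cross $U$. Let $\gamma$ consist of $\nu$, then $E_s$ for $s$ in a long interval, then the reverse of $\nu$. We slow down at the junctions, where the Legendrian is disjoint from $U$.

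We check the hypotheses of Lemma \ref{lem:path}. The loop $\gamma$ is null-homotopic. Its suspension misses $U\times\R$: over $\nu$ and its reverse because $w\ne0$, and over the middle part because $F$ is admissible. The loop $E_s$ starts non-positive and ends non-negative, so there is no turning at $E_\ell$. The only turning times are $s=0$ in case (1), and $s=0,1,2$ in case (2). At these times the domain of $F(\cdot,s)$ is isotopic to $\Omega$. For large $R'$, it follows that $E_s$ is isotopic to $E$ in $M\setminus U$, and so is split from $U$.

Thus $\widehat U\cup\widehat\gamma$ is the unlink in $M_1$. The box $B_R\subset B_{R'}\times T^*\R$ meets it in the zero section and $j^1F$. This proves (1) and (2).

For (3), write $\Omega=\Omega_{\ell+\rho}$, with $\rho\le0$ supported in $\{|x_m|<1\}$. Choose $\rho_0\le\rho$, compactly supported in $\{|x_m|<2\}$, with $\partial_1(\ell+\rho_0)>0$. Then $\Omega_{\ell+\rho_0}$ is isotopic to $H$. Let $\rho'$ be the translate of $\rho$ by $10$ in the $x_m$-direction, and apply (2) to
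\[
f_1=\ell+\rho,\qquad f_0=f_2=\ell+\rho_0+\rho'.
\]
The function $F-\ell$ is a sum of two terms whose supports are separated by $\{x_m=5\}$. Translate the second term arbitrarily far away and restrict to a smaller box. This shows that the domain defined by the first term also belongs to $\cD$. That domain is a homotopy pushout of two contractible spaces along $\Omega$.
\end{proof}

Call a domain $\Omega\subset\R^m$ \emph{thin} if it is obtained from $H$ by attaching handles of index at most $k$, where $m\ge2k+6$.

\begin{lemma}\label{lem:thin}
\begin{enumerate}
\item Any domain containing $H$ becomes thin after sufficiently many thickenings.
\item Let $\Omega,\Omega'\subset\R^m$ be thin. After an isotopy of $\Omega$, any based map $\Omega\to\Omega'$ is homotopic to an inclusion.
\item Thin domains in $\R^m$ which are simply connected and homotopy equivalent are isotopic.
\end{enumerate}
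\end{lemma}

\begin{proof}
(1) Write $f=\ell-\rho$ with $\rho\ge0$ generic. The handles of $\Omega_f$ correspond to the critical zeros of the family $\ell-t\rho$, $0\le t\le1$. The family $\ell-t\sigma\rho$ has the same critical zeros, placed at $s=0$, with one more positive direction in the Hessian. So thickening increases $m$ and preserves the indices of the handles.

Parts (2) and (3) are the standard facts about stable thickenings \cite{Wall}. Shrink $\Omega$ onto the union of $H$ and a spine of dimension at most $k$. By general position, the given map is homotopic to an embedding of the spine in $\Omega'$, and any two embeddings of the spine in $\R^m$ are ambient isotopic. This proves (2). If the map is a homotopy equivalence of simply connected domains, the region between $\Omega$ and $\Omega'$ is a simply connected $h$-cobordism, since the spines have codimension at least three. It is a product by the $h$-cobordism theorem.
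\end{proof}

Let $\cX$ be the class of finite spectra $X$ such that some suspension of $X$ is equivalent to $\Sigma^\infty\Omega$ with $\Omega\in\cD$.

\begin{corollary}\label{cor:cone}
If $X\in\cX$ and $\phi:X\to X$ is any map, then $X\vee\cone(\phi)\in\cX$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:operations}(3) and the Freudenthal theorem, we may represent a suspension of $X$ by $\Omega\in\cD$, and $\phi$ by a based self-map of $\Omega$. By Proposition \ref{prop:operations}(1) and Lemma \ref{lem:thin}(1), we may take $\Omega$ thin.

Apply Lemma \ref{lem:thin}(2), moving the target by the inverse isotopy. We obtain domains $\Omega_0\supset\Omega\subset\Omega_2$, both isotopic to $\Omega$, such that the first inclusion is null-homotopic and the second represents $\phi$. Choose defining functions $f_0,f_2\le f_1\le\ell$ and apply Proposition \ref{prop:operations}(2). The homotopy pushout is $\Omega\vee\cone(\phi)$.
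\end{proof}

\section{Proof of the main results}\label{s:proofs}

\subsection{Proof of Theorem \ref{thm:clasp}}

We first record the flexible direction, which is also needed for Theorem \ref{thm:main}.

\begin{proposition}\label{prop:OT}
In an overtwisted contact manifold $M$ of dimension $2m+1\ge5$, every local link of linking number zero is split.
\end{proposition}

\begin{proof}
We may assume that the link $U\cup E$ lies in a Darboux ball $B$ disjoint from an overtwisted disk. Let $E'$ be a saucer in a small ball $B'\subset B\setminus U$. By (L2), both $E$ and $E'$ are loose in $M\setminus U$. By (L1), it suffices to show that they are formally isotopic there.

The manifold $B\setminus U$ is simply connected, and the linking number identifies $\pi_m(B\setminus U)$ with $\Z$. So $E$ and $E'$ are homotopic in $B\setminus U$. Since $m\ge2$, there is a smooth isotopy $d_t$ between them in $B\setminus U$ \cite{Haefliger}. There is also a Legendrian isotopy $e_t$ between them in $B$.

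The inclusion $\Emb(S^m,B')\to\Emb(S^m,B)$ is a weak equivalence. After appending a loop in $B'$ to $d_t$, we may therefore assume that $d_t$ and $e_t$ are homotopic relative to their endpoints in $\Emb(S^m,B)$. Formal Legendrian embeddings fiber over smooth embeddings, so $d_t$ lifts to a formal Legendrian isotopy from $E$ to $E'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clasp}]
Part (1) follows from Propositions \ref{prop:loose} and \ref{prop:descent}. If one component of the unlink clasps the other, then the standard unknot is loose by (1), and $Y$ is overtwisted by (L2).

Conversely, start with a split local link whose fronts cross. Near two points of the crossing locus, push one sheet through cubic tangencies whose quadratic forms have indices $0$ and $1$. The result is a local link with a clasp, and its linking number is $\pm(1-1)=0$. If $Y$ is overtwisted, this link is split by Proposition \ref{prop:OT}.
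\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We use the thick subcategory theorem \cite[Theorem 7]{HS} in the following integral form; see \cite[\S9]{Balmer}.

\begin{quote}
\emph{Let $\cT$ be a class of finite spectra closed under equivalences, shifts, cones and retracts. If $\cT$ contains a spectrum with non-zero rational homology, then it contains the sphere spectrum.}
\end{quote}

\begin{lemma}\label{lem:sphere}
If $\cX$ contains a spectrum $X_0$ with non-zero rational homology, then it contains a spectrum of the form $S^j\vee X'$.
\end{lemma}

\begin{proof}
Call a spectrum a \emph{descendant} of $X$ if it is obtained from $X$ by finitely many operations $X\mapsto X\vee\cone(\phi)$. All descendants of $X_0$ lie in $\cX$ by Corollary \ref{cor:cone}. A spectrum is a retract of each of its descendants. Taking $\phi=0$ gives $X\vee X\vee\Sigma X$. Hence any finite wedge of non-negative suspensions of $X$ is a retract of a descendant of $X$.

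Let $\cT$ consist of the finite spectra $T$ with the following property: every descendant of $X_0$ has a descendant of which some shift of $T$ is a retract. This class contains $X_0$ and is closed under shifts and retracts.

Let $\psi:T_1\to T_2$ be a map between members of $\cT$. Starting from any descendant of $X_0$, pass to one which has shifts of both $T_1$ and $T_2$ as retracts. Then pass to one of the form
\[
X=\Sigma^cT_1\vee\Sigma^cT_2\vee W.
\]
Let $\phi:X\to X$ be $\Sigma^c\psi$ from the first summand to the second, and zero on the other summands. Then $\Sigma^c\cone(\psi)$ is a retract of $\cone(\phi)$. So $\cT$ is closed under cones, and hence contains the sphere spectrum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $Y_k$ is overtwisted, then so is $Y_{k+1}$ \cite{CMP}, so in (1) we may assume $k\ge1$. Then $(1)\Rightarrow(3)$ is Proposition \ref{prop:OT}, and $(3)\Rightarrow(2)$ follows from Example \ref{ex:annulus}.

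Assume (2). By Proposition \ref{prop:unfold}, $\cD$ contains a domain with non-zero reduced rational homology. By Lemma \ref{lem:sphere} and further suspensions, there is a domain $\Omega\in\cD$ with
\[
\Omega\simeq S^j\vee K,
\]
where $j\ge2$ and $K$ is a simply connected finite complex. After thickening, we may assume that $\Omega\subset\R^m$ is thin and that $m$ is as large as we like compared with $j$ and $\dim K$.

We now build a second domain of the same homotopy type which visibly has a clasp. Let $\Omega_h\subset\R^m$ be a thin domain homotopy equivalent to $K$. Near a point of $\{h=0\}$, create a cancelling pair of critical points of indices $j$ and $j+1$, with the birth occurring at level zero; see \cite[\S8]{Milnor}. This gives a family $h_\delta$ which equals $g_\delta$ in local coordinates at the birth point, with $Q$ of index $j$, and has no other critical zeros.

For small $\delta>0$, only the critical point of index $j$ lies below level zero. So $\Omega_{h_\delta}$ is obtained from $\Omega_h$ by attaching a trivial $j$-handle. It is thin and homotopy equivalent to $S^j\vee K$. By Lemma \ref{lem:thin}(3), it is isotopic to $\Omega$.

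Consequently the unlink $U\cup E$ in $Y_{m-n}$ has a chart in which $U$ is the zero section and $E$ is $j^1h_\delta$. Letting $\delta\to0$ inside this chart shows that $E$ clasps $U$. By Theorem \ref{thm:clasp}(2), $Y_{m-n}$ is overtwisted.
\end{proof}

Corollary \ref{cor:rigid} is the contrapositive of $(2)\Rightarrow(1)$.

\subsection{Proof of Theorem \ref{thm:surgery}}

We will find a standard unknot in the surgered manifold which clasps the surgery sphere.

\begin{lemma}\label{lem:equator}
Let $\Lambda\subset Y$ be a Legendrian sphere, and let $h:\Lambda\to\R$ vanish transversely along a standard equator and nowhere else. For small $\epsilon>0$, the graph $j^1(\epsilon h)$ is a standard unknot in $Y_{+1}(\Lambda)$.
\end{lemma}

\begin{proof}
Up to isotopy in the complement of $\Lambda$, we may take $h=q_0$ in the model of \S\ref{ss:surgery}. The graph is then
\[
p=\epsilon\bigl(e_0-\tfrac12q_0q\bigr),\qquad |q|=1.
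\]
Since $p_0>0$ on it, it lies in the chart $\{p_0=1\}$ of $S_-$. Write $\bar q=(q_1,\dots,q_n)$. In the coordinates $u=(p_1,\dots,p_n)$ and $\eta=-(q_1,\dots,q_n)$ of this chart, the Legendrian is
\[
u=-\frac{q_0\,\bar q}{1+|\bar q|^2},\qquad \eta=-\frac{\epsilon^2}{4}\bigl(1+|\bar q|^2\bigr)^2\,\bar q,\qquad q_0=\pm\sqrt{1-|\bar q|^2}.
\]
The map $\bar q\mapsto\eta$ is a diffeomorphism between balls. So, after exchanging the roles of $u$ and $\eta$, this is a rotationally symmetric saucer. Changing $\epsilon$ acts by the contact dilation of the variables $(\eta,\zeta)$. Hence for small $\epsilon$ the saucer can be shrunk within any given neighborhood of the dual sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surgery}]
Take $\Lambda=\Lambda_\delta$ with $\delta$ small. In a chart whose size does not depend on $\delta$, its two branches are the graphs of $0$ and $g_\delta$. Since $n\ge2$, we can choose $h$ as in Lemma \ref{lem:equator} which equals $-x_1$ on both branches. For $\epsilon\ll\delta^2$, the Legendrian $U=j^1(\epsilon h)$ then has two branches in the chart, the graphs of
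\[
-\epsilon x_1\qquad\text{and}\qquad g_\delta-\epsilon x_1.
\]

Let $\chi\ge0$ be a cutoff function, independent of $\delta$, which is supported in the chart and equals $1$ near the origin. Deform the first branch of $U$ through the graphs of
\[
\varphi_\tau=-(\epsilon+\tau\chi)x_1,\qquad 0\le\tau\le\delta^2-\epsilon.
\]
We check which of the other three branches it can meet.
\begin{itemize}
\item Zero is a regular value of $\varphi_\tau$, so it never meets the first branch of $\Lambda$.
\item Near the origin, $(g_\delta-\epsilon x_1)-\varphi_\tau=g_{\delta''}$ with $(\delta'')^2=\delta^2-\tau\ge\epsilon$. So it never meets the second branch of $U$ there.
\item Near the origin, $g_\delta-\varphi_\tau=g_{\delta'}$ with $(\delta')^2=\delta^2-\epsilon-\tau$. So it meets the second branch of $\Lambda$ there only at the final time, and only over the origin.
\end{itemize}
Where $\chi\neq1$, the last two differences are $C^1$-close to $g_0$, which has no critical points in that region. So no other intersections occur.

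Subtract $g_\delta$ from $z$, so that the second branch of $\Lambda$ becomes the zero section, and replace $x_1$ by $-x_1$. The moving branch becomes the graph of $\frac13x_1^3-(\delta')^2x_1-Q(x')$, with $\delta'\to0$. Thus $U$ clasps $\Lambda$.

By Proposition \ref{prop:loose}, $U$ is loose in $Y_{+1}(\Lambda)$. By Lemma \ref{lem:equator}, it is a standard unknot there. So $Y_{+1}(\Lambda)$ is overtwisted by (L2).
\end{proof}

\end{document}
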